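\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\C}{\mathsf{C}}
\newcommand{\G}{\mathsf{G}}

\title{On the exact amount of statistical dependence near a critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Macroscopic parts of a system cease to be statistically independent near a critical point, and it has been argued heuristically that mean-field theory describes this loss correctly. We prove an exact form of this claim for the nearest-neighbour Ising model in every dimension $d\ge5$. The mutual information between \emph{all} the spins of two separated regions of size $L$ stays bounded, even at the critical point. It converges to the value given by the Gaussian Landau--Ginzburg theory, a universal function of the two shapes and of $L/\xi$, where $\xi$ is the correlation length. Up to an arbitrarily small error, finitely many block magnetizations carry the whole dependence. We also find the sharp order of the largest correlation between arbitrary observables of two critical cubes.
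\end{abstract}

\section{Dependence between two blocks near a critical point: a finite breakdown of statistical independence}

In Landau's account of statistical physics, the distribution function of two macroscopic subsystems factorizes, $\rho_{12}=\rho_1\rho_2$ \cite{LL}. Singh \cite{Singh} argued that a diverging correlation length destroys this property, that the resulting large fluctuations are real, and that mean-field theory reproduces them. He also stressed the role of averages of the order parameter over long distances. His argument is qualitative. To test it one must measure how far $\rho_{12}$ is from $\rho_1\rho_2$, and the natural measure is the mutual information
\[
I(\sigma_A;\sigma_B)=\sum\rho_{12}\log\frac{\rho_{12}}{\rho_1\rho_2}.
\]

The general bound on $I$ is the area law, of order $L^{d-1}$ for regions of size $L$ \cite{area}. At fixed high temperature there is exponential mixing \cite{Peyre}, and this extends to every fixed $\beta<\beta_c$ \cite{DSS}, with constants that depend on $\beta$. At $\beta_c$, random currents are known to mix across widely separated scales \cite{ADC,Panis}. In $d=3$ a distant plus boundary has recently been shown to raise probabilities by at most a constant factor \cite{LMX}. No such worst-case bound is possible for $d\ge5$, where a plus boundary induces a magnetization of order $1/L$ \cite{EGPS}, far above the typical value $L^{1-d/2}$.

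For $d\ge5$ block spins are asymptotically Gaussian \cite{triv}. This bounds $I$ only from below, since the microscopic spins might share much more than their averages do. That the most relevant operators carry the information across a buffer is the premise of the information-theoretic renormalization group. It has been derived for a wide buffer, assuming a conformal field theory \cite{RSMI}.

We show that for $d\ge5$ the microscopic spins share nothing more, and we compute the limit of $I$. To our knowledge, even the boundedness of $I$ is new in these dimensions.

\paragraph{Statements.}
Let $d\ge5$ and $\beta_c/2\le\beta\le\beta_c$. Let $\mu$ be the zero-field Gibbs state of the nearest-neighbour Ising model on $\Z^d$, and $G(x,y)=G(x-y)=\langle\sigma_x\sigma_y\rangle$. We write $|\cdot|$ for the sup norm, in which distances are measured, and $\|\cdot\|$ for Euclidean and operator norms. The closed $r$-neighbourhood of $A$ is $A^r$. Put
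\[
\xi^2=\frac{\sum_x\|x\|^2G(x)}{2d\sum_xG(x)},\qquad \xi(\beta_c)=\infty,\qquad g(x)=(1+|x|)^{2-d}e^{-c|x|/\xi}.
\]
Constants $c,C>0$, including the one in $g$, may change from line to line. In this section they depend only on $d$. ``In a field'' refers to $\mu$ tilted by $e^{h\cdot\sigma}$, with $h$ finitely supported and of arbitrary signs. The maximal correlation $\mathcal R(A,B)$ is the largest correlation coefficient between a function of $\sigma_A$ and a function of $\sigma_B$.

\begin{theorem}\label{t1}
Let $A,B\subset\Z^d$ be finite, and let $r,s\ge1$ satisfy $\dist(A^r,B^s)\ge\max(r,s)$. In any field,
\[
\max\{I(\sigma_A;\sigma_B),\ \mathcal R(A,B)^2\}\le C\mathcal B,\qquad
\mathcal B=\frac1{r^2s^2}\sum_{x\in A^r,\ y\in B^s}g(x-y)^2 .
\]
At $\beta_c$ and zero field, for two cubes of side $r$ at distance $D\ge3r$, both $I$ and $\mathcal R^2$ are of exact order $(r/D)^{2(d-2)}$.
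\end{theorem}

The Landau--Ginzburg weight $\exp(-\frac12\int\|\nabla\phi\|^2+m^2\phi^2)$ defines a Gaussian field $\phi$ on $\R^d$. Let $\mathcal H$ be the Hilbert space of distributions with squared norm $\int|\hat f(p)|^2(\|p\|^2+m^2)^{-1}dp$. For compact $A$, let $\mathcal H_A$ consist of those supported in $A$. The mutual information of $\phi$ between $A$ and $B$ is \cite{GY}
\[
\mathcal I_m(A,B)=-\tfrac12\sum_i\log(1-\theta_i^2),
\]
where the $\theta_i$ are the singular values of the product of the orthogonal projections on $\mathcal H_A$ and $\mathcal H_B$. It does not change when $\phi$ is multiplied by a constant. We set $\mathcal I_\infty=0$ and $A_L=LA\cap\Z^d$.

\begin{theorem}\label{t2}
Let $A,B\subset\R^d$ be disjoint closures of bounded Lipschitz domains. Let $L\to\infty$ and $\beta=\beta_L$, with $L/\xi\to m\in[0,\infty]$. Then, under $\mu$,
\[
I(\sigma_{A_L};\sigma_{B_L})\longrightarrow\mathcal I_m(A,B),
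\]
and the limit lies in $(0,\infty)$ when $m<\infty$.

Moreover, for each $\varepsilon>0$ there is a finite list of cubes in $A$ and in $B$ with the following property. If $M_A,M_B$ are the magnetizations of these cubes dilated by $L$, then for large $L$ the relative entropy of $\rho_{12}$ with respect to
\begin{equation}\label{fact}
\rho_1\,\rho_2\,\frac{\mu(M_A,M_B)}{\mu(M_A)\,\mu(M_B)}
\end{equation}
is at most $\varepsilon$.
\end{theorem}

\paragraph{Known results that we use.}
Finite-volume inequalities are carried to $\mu$ by the limit with free boundary conditions.

(a) In a ferromagnet with arbitrary fields, a spin covariance is nonnegative (FKG) and at most its zero-field value \cite[Corollary 1.3]{DSS}. Spins fixed on a set $S$ act as fields on their neighbours. So in any field, for $x,y\notin S$,
\begin{equation}\label{dss}
0\le\Cov(\sigma_x,\sigma_y\mid\sigma_S)\le G_S(x,y)\le G(x,y),
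\end{equation}
where $G_S$ is the zero-field correlation with all bonds touching $S$ cut.

(b) The infrared bound \cite{FSS} gives $f\cdot Gf\le C\,f\cdot(-\Delta)^{-1}f$.

(c) Let $\lambda(\beta)$ be the least $k\ge1$ for which some set $T\ni0$ of diameter at most $2k$ satisfies
\[
\beta\sum_{u\in T,\ v\notin T,\ u\sim v}\langle\sigma_0\sigma_u\rangle_{T,\beta}<\tfrac12 .
\]
Duminil-Copin and Panis \cite{DP} proved that $\lambda\le C(\beta_c-\beta)^{-1/2}$, that $G(x)\le C|x|^{2-d}e^{-c|x|/\lambda}$, and that $G(x)\ge c|x|^{2-d}$ for $1\le|x|\le\lambda$. Hence $\xi\asymp\lambda$ and $G\le Cg$.

(d) For bounded, compactly supported $f$, let $X_L(f)=L^{-(d+2)/2}\sum_xf(x/L)\sigma_x$. Every joint limit law of finitely many such variables is Gaussian \cite{triv}. (The tree bound makes the fourth cumulant $O(L^{4-d})$, and Newman's Lee--Yang inequalities control the higher ones.)

\medskip
The proof of Theorem \ref{t1} rests on two observations. Spins that have already been revealed screen the others, and a sparse random set of them is enough for this. The first lemma is a variant of Peyre's tensorization bound \cite{Peyre}, combined with (\ref{dss}).

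\begin{lemma}\label{order}
List two disjoint sets as $A=\{x_1,x_2,\dots\}$ and $B=\{y_1,y_2,\dots\}$. Let $S_{ij}$ consist of the sites before $x_i$ and those before $y_j$, and put $e_{ij}=G_{S_{ij}}(x_i,y_j)$. In any field,
\[
I(\sigma_{x_i};\sigma_{y_j}\mid\sigma_{S_{ij}})\le e_{ij}^2,\qquad
\max\{I(\sigma_A;\sigma_B),\mathcal R(A,B)^2\}\le\sum_{i,j}e_{ij}^2 .
\]
\end{lemma}

\begin{proof}
Fix the spins on $S_{ij}$ and write $x=x_i$, $y=y_j$. The ratio $\Cov(\sigma_x,\sigma_y)/\Var\sigma_x$ is half the change in the mean of $\sigma_y$ when $\sigma_x$ goes from $-1$ to $+1$. It therefore does not depend on the field at $x$. Choosing that field so that $\Var\sigma_x=1$, we see from (\ref{dss}) that the ratio is at most $e_{ij}$. The same holds with $x$ and $y$ exchanged, so the squared correlation coefficient is at most $e_{ij}^2$.

For binary variables this square is the $\chi^2$ divergence from independence, which dominates the mutual information. The chain rule $I(\sigma_A;\sigma_B)=\sum_{i,j}I(\sigma_{x_i};\sigma_{y_j}\mid\sigma_{S_{ij}})$ gives the bound on $I$.

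Next, fix the spins before $y_j$ and reveal $A$ site by site. Summing the squared martingale increments gives $\Var\E[\sigma_{y_j}\mid\sigma_A]\le\sum_ie_{ij}^2\Var\sigma_{y_j}$. Under this conditioning, the squared correlation of $\sigma_{y_j}$ with any $F(\sigma_A)$ is thus at most $\sum_ie_{ij}^2$. Revealing $B$ site by site now gives $\Var\E[F\mid\sigma_B]\le\sum_{i,j}e_{ij}^2\Var F$.
\end{proof}

\begin{lemma}\label{screen}
Suppose that each site within distance $w$ of $x$ belongs to $S$ independently with probability $p$, and that $|x-y|\ge w>0$. Then
\[
\E\,G_S(x,y)\le Ce^{-cw\sqrt p}g(x-y).
\]
\end{lemma}

\begin{proof}
For each such site $z$ and each $i\le d$, cut the bond from $z$ in the $i$th positive direction independently with probability $p/d$. This can be coupled so that every cut bond touches $S$. By Griffiths' inequalities it suffices to bound the mean correlation in this diluted model.

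As in \cite{OPG}, we use concavity in each coupling. For a bond $e$, with $\sigma_e$ the product of its two spins,
\[
\partial_{J_e}^2\langle\sigma_x\sigma_y\rangle=-2\langle\sigma_e\rangle\Cov(\sigma_x\sigma_y,\sigma_e)\le0 .
\]
By Jensen's inequality we may replace each random coupling by its mean. All couplings within distance $w$ of $x$ are then at most $\beta'=\beta_c(1-p/d)$, and none exceeds $\beta$.

The Simon--Lieb inequality \cite{SL} states that, for $x\in T$ and $y\notin T$,
\[
\langle\sigma_x\sigma_y\rangle\le\sum_{u\in T,\ v\notin T}J_{uv}\langle\sigma_x\sigma_u\rangle_T\langle\sigma_v\sigma_y\rangle .
\]
Apply it with translates of the set given by (c) at $\beta'$. Each application gains a factor $\frac12$ and moves the starting point by at most $2\lambda(\beta')+1\le Cp^{-1/2}$. We can iterate $\lfloor cw\sqrt p\rfloor$ times while staying within $w/2$ of $x$. The last factor is at most $Cg(x-y)$.
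\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Fix $K\ge1$. At stage $k=0,1,\dots$ mark each site of $A^{r/(k+1)}$ independently with probability $p_k=\min(1,2^kK/r^2)$, and call the marked set $S_k$. Stop after the first stage with $p_k=1$, when all of $A$ has been marked. Construct sets $S'_k$ for $B$ and $s$ in the same way, independently. List the marked sites stage by stage, skipping repetitions, and apply Lemma \ref{order} to the two lists.

A pair $x\in S_k$, $y\in S'_l$ contributes at most $G_{S_{k-1}}(x,y)\,G_{S'_{l-1}}(x,y)$, where $S_{-1}=S'_{-1}=\emptyset$. For $k\ge1$, the ball of radius $r/(k(k+1))$ around $x$ was marked with density $p_{k-1}=2^{k-1}K/r^2$, so Lemma \ref{screen} applies. By independence of the marks, the stages $(k,l)$ contribute on average at most $Ca_ka_l\mathcal B$, where
\[
a_0=K,\qquad a_k=2^kK\exp\Big(-\frac{c\sqrt{2^{k-1}K}}{k(k+1)}\Big)\quad(k\ge1).
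\]
Since $\sum_{k\ge1}a_k\le CK^{-2}$, the choice $K=1$ proves the upper bound.

We record a by-product. Let $P_A=(S_0,\sigma_{S_0})$ and $P_B=(S_0',\sigma_{S_0'})$. The chain-rule terms with $k=l=0$ add up, on average, to $I(P_A;P_B)$. Therefore
\begin{equation}\label{sparse}
I(\sigma_A;\sigma_B)\le I(P_A;P_B)+C\mathcal B/K .
\end{equation}

For the two cubes, take $s=r$, so that $\mathcal B\le C(r/D)^{2(d-2)}$. Let $X,X'$ be their magnetizations, normalized to variance one. By (c), $\mathcal R\ge\theta:=\E XX'\ge c(r/D)^{d-2}$. By (\ref{dss}), no tilt raises the variance of $X$ or $X'$, so both have moment generating function at most $e^{z^2/2}$. Under $\rho_1\rho_2$ this gives $\E e^{zXX'}\le(1-z^2)^{-1/2}$ for $|z|<1$. The variational formula for relative entropy, with $z=\theta/2$, yields
\[
I\ge\tfrac12\theta^2+\tfrac12\log(1-\theta^2/4)\ge\theta^2/3 .\qedhere
\]
\end{proof}

\section{Why does the mean-field theory give the exact amount of dependence?}

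By (\ref{sparse}), a fraction of order $L^{-2}$ of the spins carries almost all the information. These are still of order $L^{d-2}$ spins. We first replace them by noisy readings of all the spins, then replace the readings by finitely many block averages, and finally identify the Gaussian law of those averages.

Put $\psi=\sigma/L$. A \emph{reading of strength $\tau$} on a finite set is the family $Y_x=\tau\psi_x+\sqrt\tau\,\zeta_x$, with fresh independent standard Gaussians $\zeta_x$. Because $\psi_x^2$ is constant, conditioning on $Y$ tilts the measure by $e^{Y\cdot\psi}$. So (\ref{dss}) and Theorem \ref{t1} remain valid after conditioning. Strengths add when independent readings are summed, and the sum is a sufficient statistic.

For a function $F$ of the spins, and a further reading $Y'$ of strength $\tau_z$ at site $z$, It\^o's isometry gives the filtering identity
\begin{equation}\label{ito}
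\E\big(\E[F\mid Y,Y']-\E[F\mid Y]\big)^2=\int_0^1\sum_z\tau_z\,\E\Cov(F,\psi_z\mid Y,Y'_s)^2\,ds ,
\end{equation}
where $Y'_s$ has strength $s\tau_z$. This is the setting of stochastic localization \cite{Eldan}, which was combined with (\ref{dss}) in \cite{BD}.

\paragraph{From revealed spins to readings.}
We compare the two kinds of observation one site at a time, as in \cite{PW}.

\begin{lemma}\label{swap}
There is $C_0=C_0(d)$ with the following property. Let $P$ reveal each spin of a finite set independently with probability $p\le1/C_0$. Let $Y$ be a reading of strength $C_0pL^2$ on the same set. Then, under $\mu$,
\[
I(P;Z)\le I(Y;Z),\qquad \E\Cov(\sigma_x,\sigma_y\mid Y)\le\E\Cov(\sigma_x,\sigma_y\mid P),
\]
for all $x,y$ and every $Z$ that is conditionally independent of $(P,Y)$ given $\sigma$.
\end{lemma}

\begin{proof}
Change the observation at one site $z$, and let $O$ be the observations at the other sites. Put $t=C_0p\le1$. Then $V=\Var(\sigma_z\mid O)\ge\cosh^{-2}(2d\beta_c)$.

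Let $\Delta=\E[\sigma_z\mid O,Z]-\E[\sigma_z\mid O]$. By the $\chi^2$ bound,
\[
I(P_z;Z\mid O)=p\,I(\sigma_z;Z\mid O)\le p\,\E[\Delta^2/V].
\]
The laws of $Y_z$ given $O$ and given $(O,Z)$ are at total variation distance at least $c\sqrt t\,|\Delta|$. Pinsker's inequality gives $I(Y_z;Z\mid O)\ge ct\,\E\Delta^2$. For large $C_0$ this proves the first claim.

Given $O$, the mean $\E[\sigma_x\mid O,\sigma_z]$ is affine in $\sigma_z$. Observing $z$ therefore lowers the expected covariance by
\[
V^{-2}\Cov(\sigma_x,\sigma_z\mid O)\Cov(\sigma_y,\sigma_z\mid O)\ge0
\]
times the variance of the updated mean of $\sigma_z$. That variance is $pV$ for $P_z$. For $Y_z$ it is at least $tV^2/(1+tV)$, by linear estimation, and this exceeds $pV$ for large $C_0$.
\end{proof}

\paragraph{The response to a distant spin is smooth.}
Fix an integer $a$ such that $\Lambda=([-a,a)^d)_L$ contains all the sets in play. Constants may now depend on $a$ and on the strength $\tau$. A \emph{block of generation $n$} is $b_L$, for a half-open dyadic cube $b$ of side $2^{-n}$. Let $\Pi_n$ be the operator of averaging over these blocks, and $Q_n=1-\Pi_n$. Let $\G=G/L^2$. By (\ref{dss}) and (c), the covariance matrix of $\psi_\Lambda$ has norm at most some $\kappa=\kappa(a,d)$ in every field. Hence in every field
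\begin{equation}\label{subg}
\log\E\,e^{v\cdot(\psi-\E\psi)}\le\kappa\|v\|^2/2\qquad(v\in\R^\Lambda).
\end{equation}

\begin{lemma}\label{smooth}
Let $Y$ be a reading of strength at most $\tau$ at each site of $\Lambda$, and let $\C$ be the covariance matrix of $\psi_\Lambda$ given $Y$. Let $U,V$ be finite unions of dyadic cubes at positive distance, and let $\C_{UV}$ be the submatrix indexed by $U_L\times V_L$. Uniformly in the strengths,
\[
\lim_{n\to\infty}\limsup_{L\to\infty}\E\|Q_n\C\|=0,\qquad
\lim_{n\to\infty}\limsup_{L\to\infty}\E\|Q_n\C_{UV}\|_{\rm HS}^2=0,
\]
where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and $u=2^{-j}\le\varepsilon/4$, and take $n>j$ and $L$ large. Let $b$ be a block of generation $j$, of side about $\ell=uL$. A subscript $b$ denotes restriction to $b\times b$.

We first show that the reading hardly changes the covariance inside $b$. The matrix $\G_b-\C_b$ has entries between $0$ and those of $\G$. The expected sum of its entries is the variance of $\E[\sum_{x\in b}\psi_x\mid Y]$. By (\ref{ito}) and (\ref{dss}) this is at most
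\[
\tau\sum_z\Big(\sum_{x\in b}\G(x,z)\Big)^2\le C\ell^{d+4}L^{-4},
\]
where we used $d>4$. For $0<\eta<1$, the entries with $|x-x'|\le\eta\ell$ form a matrix of norm at most $C\eta^2u^2$, by its row sums. The other entries are at most $C(\eta\ell)^{2-d}L^{-2}$, so their expected sum of squares is at most $C\eta^{2-d}u^6$. Taking $\eta=u^{1/d}$ gives $\E\|\G_b-\C_b\|\le Cu^{2+2/d}$.

The infrared bound and the Poincar\'e inequality on blocks give $\|Q_n\G_bQ_n\|\le C4^{-n}$. Therefore
\begin{equation}\label{local}
\E\|Q_n\C_bQ_n\|\le C(4^{-n}+u^{2+2/d}).
\end{equation}

Now let $\dist(y,b)\ge\varepsilon L$ and $v=Q_n(1_b\,\C(\cdot,y))$. Then
\[
\|v\|^2=\Cov(v\cdot\psi,\psi_y\mid Y)\le L^{-1}\,\mathcal R(b,\{y\})\,\|Q_n\C_bQ_n\|^{1/2}\|v\| .
\]
Theorem \ref{t1}, in the field produced by $Y$ and with $r=\ell$, $s=1$, gives $\mathcal R(b,\{y\})^2\le C\ell^{d-2}(\varepsilon L)^{4-2d}$.

Let $\C^{\rm far}$ keep those entries $\C(x,y)$ for which $y$ is at distance at least $\varepsilon L$ from the generation-$j$ block of $x$. Summing over $O(u^{-d})$ blocks and $O(L^d)$ sites $y$, and using (\ref{local}), we get
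\[
\E\|Q_n\C^{\rm far}\|_{\rm HS}^2\le C\varepsilon^{4-2d}\big(4^{-n}u^{-2}+u^{2/d}\big).
\]
This tends to zero when $n\to\infty$ and then $j\to\infty$. For $\varepsilon<\dist(U,V)$ we obtain the second claim. The first follows because $\|\C-\C^{\rm far}\|\le C\varepsilon^2$, by row and column sums.
\end{proof}

\paragraph{From readings to block averages.}
A \emph{coarse reading} is a vector $W=T\psi+\zeta$ of fixed dimension, with fresh standard Gaussian noise $\zeta$. Each coordinate of $T\psi$ is a combination of the variables $X_L(1_b)$, for a fixed finite family of dyadic cubes $b$, with coefficients that converge as $L\to\infty$. If $Y$ is a reading on a union of dyadic cubes, then $\Pi_nY$ is a coarse reading after normalization.

\begin{lemma}\label{coarse}
Let $U,V$ be as above, with $V$ possibly empty. Let $Y$ and $Y'$ be readings of strength $\tau$ on $U_L$ and $V_L$. Let $Z=(Y',W)$, where $W$ is a coarse reading or is absent. For each $\varepsilon>0$ one can split $Y=Y_1+\dots+Y_q$ into independent readings, and choose $n_1,\dots,n_q$ independent of $L$, so that
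\[
\limsup_{L\to\infty}\big[I(Y;Z)-I(\Pi_{n_1}Y_1,\dots,\Pi_{n_q}Y_q;Z)\big]\le\varepsilon .
\]
\end{lemma}

\begin{proof}
Choose $q$ so that each part has strength $\delta=\tau/q\le1/(2\kappa)$. We claim that, for each $i$ and each $Z$ of the stated form,
\begin{equation}\label{claim}
\lim_{n\to\infty}\limsup_{L\to\infty}I(Q_nY_i;Z\mid Y_{<i},\Pi_nY_i)=0 .
\end{equation}

Given $Y_{<i}$, the density of $Y_i$ at $y$ is proportional to $e^{-\|y\|^2/2\delta}\,\E[e^{y\cdot\psi}\mid Y_{<i}]$. The Hessian of minus its logarithm is at least $1/\delta-\kappa\ge1/(2\delta)$. (This use of Gaussian smoothing is taken from \cite{BB}.) The same bound holds on each affine subspace where $\Pi_ny$ is fixed.

Conditioning also on $Z$ changes the gradient of the log-density by
\[
\Delta=\E[\psi_{U_L}\mid Y_{\le i},Z]-\E[\psi_{U_L}\mid Y_{\le i}].
\]
The Bakry--\'Emery logarithmic Sobolev inequality \cite{BE} therefore bounds the information in (\ref{claim}) by $\delta\,\E\|Q_n\Delta\|^2$.

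Write $\Delta=\Delta_1+\Delta_2$, by adding first $Y'$ and then $W$ to the conditioning. By (\ref{ito}),
\[
\E\|Q_n\Delta_1\|^2=\tau\int_0^1\E\|Q_n\C_{UV}\|_{\rm HS}^2\,ds ,
\]
with $\C$ taken given $(Y_{\le i},Y'_s)$. This vanishes in the limit by Lemma \ref{smooth}.

For $\Delta_2$, let $\pi$ be the law of $\psi$ given $(Y_{\le i},Y')$, and $\C$ its covariance. Conditioning on $W$ multiplies $\pi$ by a density $w\propto e^{-\|W-T\psi\|^2/2}$. Jensen's inequality gives
\[
w\le e^J,\qquad J=\tfrac12\int\|W-T\psi'\|^2\,\pi(d\psi').
\]
By (\ref{subg}), $\E J^2$ is bounded uniformly in $L$. Since $\Delta_2=\Cov_\pi(w,\psi_{U_L})$, Cauchy--Schwarz gives $\|Q_n\Delta_2\|^2\le e^J\|Q_n\C\|$. The entropy of $w\pi$ relative to $\pi$ is at most $J$, so (\ref{subg}) also gives $\|\Delta_2\|^2\le2\kappa J$. For every $t>0$, then,
\[
\E\|Q_n\Delta_2\|^2\le e^t\,\E\|Q_n\C\|+2\kappa\,\E J^2/t .
\]
Lemma \ref{smooth}, followed by $t\to\infty$, proves (\ref{claim}).

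Now replace $Y_q,Y_{q-1},\dots,Y_1$ by block averages, in that order. Suppose the parts after $i$ have already become a coarse reading $W_{>i}$. The information lost in replacing $Y_i$ by $\Pi_nY_i$ is
\[
I(Q_nY_i;Z\mid Y_{<i},\Pi_nY_i,W_{>i})\le I(Q_nY_i;Z,W_{>i}\mid Y_{<i},\Pi_nY_i).
\]
The pair $(Z,W_{>i})$ is again of the stated form. By (\ref{claim}) we can choose $n=n_i$ so that this loss is eventually below $\varepsilon/q$.
\end{proof}

\paragraph{The law of the block averages.}
Assume $m<\infty$. Pass to a subsequence along which $L^{-2}\sum_xG(x)\delta_{x/L}$ converges vaguely. By (b) and (c), the limit has a density $\Gamma$ with cubic symmetry, with $0\le\Gamma(x)\le C|x|^{2-d}$ and $0\le\hat\Gamma(p)\le C\|p\|^{-2}$, and $\Gamma\ne0$. By (d), for dyadic step functions $f$ the variables $X_L(f)$ converge jointly to $\phi(f)$, where $\phi$ is the Gaussian field with covariance $\Gamma$.

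The differential entropy $H(W)$ of a coarse reading converges to that of its Gaussian analogue. The upper bound holds because Gaussians maximize entropy at given covariance. The lower bound holds because $H(W)-H(\zeta)=I(T\psi;W)$, and mutual information is lower semicontinuous under weak convergence. Consequently, mutual informations between coarse readings converge.

We need the form of $\Gamma$. For large $d$ and $\beta=\beta_c$ it is known from the lace expansion \cite{Sakai}. Here it can be read off from the preceding lemmas.

\begin{lemma}\label{oz}
$\hat\Gamma(p)$ is a positive multiple of $(\|p\|^2+m^2)^{-1}$.
\end{lemma}

\begin{proof}
Let $Y$ be a reading of strength $\tau$ on $\Lambda$. Its analogue $\mathcal Y$ is $\tau\phi$ plus $\sqrt\tau$ times white noise on $[-a,a)^d$. For a dyadic step function $f$, put $Z=X_L(f)+\zeta$. Lemma \ref{coarse} and data processing give $\limsup I(Y;Z)\le I(\mathcal Y;\phi(f)+\zeta)$. Also
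\[
H(Z)-I(Y;Z)=H(Z\mid Y)\le\tfrac12\log\big[2\pi e\,(1+\E\Var(X_L(f)\mid Y))\big],
\]
with equality for the Gaussian analogue. Hence $\liminf\E\Var(X_L(f)\mid Y)\ge\Var(\phi(f)\mid\mathcal Y)$. Linear estimation from $\Pi_nY$, with $n\to\infty$, gives the matching upper bound. By polarization, the expected conditional covariances converge too.

As $a\to\infty$, the covariance of $\phi$ given $\mathcal Y$ tends to that of the Wiener filter. This is the convolution kernel $k_\tau$ with $\hat k_\tau=\hat\Gamma/(1+\tau\hat\Gamma)$. On the lattice, combine Lemma \ref{swap}, (\ref{dss}) and Lemma \ref{screen}, with $p=\tau/(C_0L^2)$ and $w=|x-y|$. Letting $L\to\infty$ and then $a\to\infty$ gives
\[
0\le k_\tau(x)\le C|x|^{2-d}e^{-c\sqrt\tau|x|},
\]
with constants depending only on $d$.

The second and fourth moments of $k_\tau$ are thus $O(\tau^{-2})$ and $O(\tau^{-3})$. By cubic symmetry,
\[
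\frac{\tau}{1+\tau\hat\Gamma(p)}=\tau-\tau^2\hat k_\tau(p)=\gamma_\tau+\alpha_\tau\|p\|^2+O(\|p\|^4/\tau),\qquad0\le\alpha_\tau\le C .
\]
As $\tau\to\infty$ the left side tends to $1/\hat\Gamma(p)$, which is finite on a set of positive measure. So $\gamma_\tau$ is bounded, and $1/\hat\Gamma=\gamma+\alpha\|p\|^2$ almost everywhere. The bounds on $\hat\Gamma$ force $\alpha>0$ and $\gamma\ge0$.

If $m=0$, then (c) gives $\Gamma\ge c|x|^{2-d}$ on all of $\R^d$, so $\gamma=0$. If $m>0$, the exponential bound in (c) lets us pass to the limit in the definition of $\xi$. This gives $m^{-2}=\int\|x\|^2\Gamma\big/\big(2d\int\Gamma\big)=\alpha/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $\varepsilon<\dist(A,B)/5$ and $r=s=\varepsilon L$. Then $\mathcal B\le C_\varepsilon e^{-c\varepsilon L/\xi}$, so Theorem \ref{t1} bounds $I$ and settles the case $m=\infty$. Let $m<\infty$. It suffices to work along a subsequence as above, because the limit will not depend on it.

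\emph{Lower bound.} Let $M_A,M_B$ be the magnetizations of the generation-$n$ blocks whose cubes lie compactly in the interiors of $A$ and $B$. By lower semicontinuity, $\liminf I(M_A;M_B)$ is at least the corresponding information for $\phi$. For a Lipschitz domain, test functions supported in the interior are dense in $\mathcal H_A$ \cite[Theorem 3.29]{McLean}, and hence so are such step functions. (On a fixed compact support, the norm of $\mathcal H$ is equivalent to that of $H^{-1}$.) By Lemma \ref{oz}, the Gaussian information increases to $\mathcal I_m(A,B)$ as $n\to\infty$. Therefore
\begin{equation}\label{lower}
\liminf_L I(\sigma_{A_L};\sigma_{B_L})\ge\sup_n\liminf_LI(M_A;M_B)\ge\mathcal I_m(A,B).
\end{equation}
The right side is positive because $\Gamma>0$. The same argument for slightly larger sets, together with mollification and Theorem \ref{t1}, shows that $\mathcal I_m(A^\varepsilon,B^\varepsilon)<\infty$ for small $\varepsilon$.

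\emph{Upper bound.} Choose finite unions of dyadic cubes with $A^\varepsilon\subset U\subset A^{2\varepsilon}$ and $B^\varepsilon\subset V\subset B^{2\varepsilon}$. Let $Y,Y'$ be readings of strength $C_0K/\varepsilon^2$ on $U_L,V_L$. For large $L$, (\ref{sparse}) and two uses of Lemma \ref{swap} give
\[
I(\sigma_{A_L};\sigma_{B_L})\le I(Y;Y')+C_\varepsilon/K .
\]
Apply Lemma \ref{coarse} to replace $Y$ by a coarse reading $W$. Apply it again, with $Z=W$, to replace $Y'$ by a coarse reading $W'$. The loss is arbitrarily small.

The limit of $I(W;W')$ is the information between noisy linear functionals of $\phi$ supported in $U$ and in $V$. By data processing it is at most $\mathcal I_m(A^{2\varepsilon},B^{2\varepsilon})$. Letting $K\to\infty$,
\[
\limsup_L I(\sigma_{A_L};\sigma_{B_L})\le\mathcal I_m(A^{2\varepsilon},B^{2\varepsilon}).
\]

Let $E_\varepsilon,F_\varepsilon$ be the projections on $\mathcal H_{A^\varepsilon},\mathcal H_{B^\varepsilon}$. As $\varepsilon\downarrow0$ they decrease strongly to $E_0,F_0$. For $\varepsilon\le\varepsilon_0$ we have $E_\varepsilon F_\varepsilon=E_\varepsilon(E_{\varepsilon_0}F_{\varepsilon_0})F_\varepsilon$. For small $\varepsilon_0$ the middle factor is compact, because its information is finite. So $E_\varepsilon F_\varepsilon\to E_0F_0$ in norm, and each singular value decreases to its limit. Dominated convergence gives $\mathcal I_m(A^\varepsilon,B^\varepsilon)\to\mathcal I_m(A,B)$. This proves the convergence.

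Finally, the relative entropy of $\rho_{12}$ with respect to (\ref{fact}) equals $I(\sigma_{A_L};\sigma_{B_L})-I(M_A;M_B)$. By the argument for (\ref{lower}), it is as small as we wish for a large fixed $n$ and large $L$.
\end{proof}

\paragraph{An example.}
Take $\beta=\beta_c$. Let $A$ be the Euclidean ball of radius $r$, and $B$ a concentric shell of inner radius $R>r$. On spherical harmonics of degree $l$, the kernel of $(-\Delta)^{-1}$ between radii $r_1\le r_2$ is proportional to $r_1^l\,r_2^{2-d-l}$. Each harmonic therefore gives one singular value, equal to $(r/R)^{l+(d-2)/2}$, and
\[
\lim_{L\to\infty}I(\sigma_{A_L};\sigma_{B_L})=-\frac12\sum_{l\ge0}\left[\binom{l+d-1}{d-1}-\binom{l+d-3}{d-1}\right]\log\Big(1-\Big(\frac rR\Big)^{2l+d-2}\Big).
\]
By the Markov property, the shell may be replaced by the whole exterior of the sphere of radius $RL$.

\section{Conclusion}

Above four dimensions the heuristic picture of \cite{Singh} becomes an exact statement. On the high-temperature side and at the critical point, two separated macroscopic regions are asymptotically independent if and only if $L/\xi\to\infty$. When independence fails, it fails by a finite amount, however many spins the regions contain. The Gaussian Landau--Ginzburg theory, supplied with the true correlation length, gives this amount exactly. Landau's factorization survives in the form (\ref{fact}), with one extra factor that involves only long-distance averages of the order parameter. Our proof uses $d\ge5$ in an essential way, and we make no claim about $d\le4$ or about the ordered phase.

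\end{document}
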